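\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{{\mathbb R}}
\newcommand\cD{{\mathcal D}}
\newcommand\cL{{\mathcal L}}
\newcommand\cU{{\mathcal U}}
\newcommand\dd{{\mathrm d}}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\vol}{vol}

\title{Smoothness and rigidity of isometries for arbitrary\\ sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
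  We prove the Myers--Steenrod theorem for all sub-Riemannian manifolds: every isometry is a smooth diffeomorphism. The structure need not be equiregular, of constant rank or complete, and abnormal minimizers are allowed. Smoothness was previously known in the equiregular case, and in general on an open dense set. We show that around any prescribed point the squared distances to generic nearby points form a smooth chart. It also follows that (i) a complete sub-Riemannian manifold is determined by its distances to any one open subset and (ii) isometries of a large class of sub-Finsler manifolds are smooth. A parallel argument produces harmonic coordinates around every point.
\end{abstract}

\section*{Introduction}

By a theorem of Myers and Steenrod \cite{ms}, the distance function of a Riemannian manifold remembers its differentiable structure: a bijection that preserves distances is a diffeomorphism. The same question arises in sub-Riemannian geometry, where lengths are measured only along curves tangent to a bracket-generating family of vector fields. It goes back to the foundational papers of Strichartz \cite{str} and Hamenst\"adt \cite{ham}.

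The classical proof follows geodesics, and it does not carry over. Sub-Riemannian length minimizers need not solve the Hamiltonian equations \cite{mont}, and they need not even be smooth \cite{nonsmooth}. The most general result so far avoids them by using hypoellipticity instead.

\begin{theorem}[Capogna and Le Donne \cite{cld}]\label{th.cld}
  An isometry between equiregular sub-Riemannian manifolds is smooth. Without equiregularity, an isometry is smooth on an open dense subset.
\end{theorem}

{\it Equiregular} means that for each $s$ the brackets of length at most $s$ span spaces of constant dimension. The hypothesis supplies a smooth volume that isometries preserve, and no such volume is available a priori at the other, {\it singular}, points. In the Grushin plane, given by the vector fields $\partial_x$ and $x\partial_y$, the canonical volume is $|x|^{-1}\dd x\,\dd y$. Singular points occur in the Martinet distribution as well, and in general they persist under perturbation.

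Theorem \ref{th.cld} leaves open whether isometries are smooth at singular points. We show that they are (Theorem \ref{th.main}).

\begin{theorem}\label{th.intro}
  Every isometry between sub-Riemannian manifolds is a smooth diffeomorphism. It is real-analytic if the two structures are.
\end{theorem}

Here the rank of the distribution may vary, and the statement is local. Besides Theorem \ref{th.cld}, the closest earlier results are the following.

\begin{enumerate}[(1)]
\item The results of \cite{str,ham}, which rely on minimizers being solutions of the Hamiltonian equations.
\item The smoothness of isometries of Carnot groups and of sub-Finsler homogeneous manifolds \cite{ldo}.
\item The smoothness of isometries of Finsler manifolds \cite{dh,mt}, which we extend to the sub-Finsler setting in Theorem \ref{th.finsler}.
\end{enumerate}

The idea of the proof is taken from work of Chirvasitu and Goswami on quantum symmetry \cite[\S 3]{cg}. They had to prove smoothness for quantum isometries of a Riemannian manifold, which cannot be applied to individual geodesics. They worked instead with the squared distance as a kernel in two variables. Its slices have differentials that span every cotangent space, so smoothness can be tested on them; and the two variables can be exchanged, so regularity in one passes to the other. Distance coordinates are of course classical in Riemannian geometry. What we borrow is their combination with this exchange.

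In our setting the kernel $D(x,y)=\frac12d(x,y)^2$ is not smooth on the diagonal, except at points where the structure is Riemannian. A theorem of Agrachev \cite{agr} and Rifford--Tr\'elat \cite{rt} says that $D(p,-)$ is smooth at a generic point $q$, but one cannot choose $q$, so this appears to give no more than Theorem \ref{th.cld}. Exchanging the variables removes the difficulty. The point under study becomes $p$, which is arbitrary, and genericity is required only of the center $q$, which is ours to choose. The outcome is Theorem \ref{th.charts}:

\begin{theorem}
  Let $p$ be any point of an $n$-dimensional sub-Riemannian manifold. For all $(q_1,\dots,q_n)$ in an open dense set of $n$-tuples near $p$, the functions $d(q_i,-)^2$ form a smooth chart around $p$.
\end{theorem}

On a complete manifold the centers can be taken anywhere. This leads to a rigidity statement in which only a small part of the distance function is given (Theorem \ref{th.data}).

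\begin{theorem}
  Let $W$ be a non-empty open subset of a complete sub-Riemannian manifold $M$. The set of functions $d(x,-)|_W$, $x\in M$, determines $M$ up to smooth isometry.
\end{theorem}

The material is arranged in five sections.

Section \ref{se.prel} collects the standard facts about controls and Lagrange multipliers that we use. Section \ref{se.dist} constructs the distance charts. It includes a proof of the Agrachev--Rifford--Tr\'elat theorem in the local, two-variable form we require.

The main results are in Section \ref{se.main}. Along with the theorems above, we show there that the isometry group is a Lie group acting smoothly, and that an isometry is determined by its first-order data at one point (Theorem \ref{th.group}).

The last two sections give further applications.
\begin{itemize}
\item Section \ref{se.finsler} treats sub-Finsler manifolds, with norms that need be neither smooth nor strictly convex.
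\item Section \ref{se.harm} replaces the distance by the Green kernel of a sub-Laplacian. This gives harmonic coordinates around every point, removing the homogeneity assumption made in \cite{npw}.
\end{itemize}

\section{Preliminaries}\label{se.prel}

\subsection{Notational conventions}

Manifolds are smooth, Hausdorff, second countable, of positive dimension and without boundary. Sub-Riemannian and sub-Finsler manifolds are connected. Smooth means $C^\infty$, and an {\it isometry} is a distance-preserving bijection. We write $d$ for distances, $\dd$ for differentials and $\pi:T^*M\to M$ for the projection.

A subset of a manifold is {\it null} if it has Lebesgue measure zero in every chart. Smooth maps between manifolds of equal dimension send null sets to null sets, and the zero set of a non-zero polynomial is null.

\subsection{Sub-Riemannian structures}

Our general references are \cite{abb,rif}. A {\it sub-Riemannian structure} on an $n$-manifold $M$ is given by smooth vector fields $X_1,\dots,X_m$ which, together with their iterated brackets, span $T_xM$ at every point. It is {\it real-analytic} if $M$ and the $X_i$ are. The $X_i$ need not be independent. Set
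\[
  \cD_x=\mathrm{span}\{X_1(x),\dots,X_m(x)\},\qquad
  |v|=\min\Big\{|a| \ :\ a\in\bR^m,\ \sum a_iX_i(x)=v\Big\}\quad (v\in\cD_x).
\]
An absolutely continuous curve $\gamma$ is {\it horizontal} if $\dot\gamma\in\cD$ almost everywhere. The distance $d(x,y)$ is the infimum of the lengths $\int|\dot\gamma|$ of the horizontal curves from $x$ to $y$. By the Chow--Rashevskii theorem it is finite and induces the manifold topology.

This definition covers any bracket-generating subbundle of $TM$ with a smooth inner product: embed it isometrically in a trivial bundle and project the standard sections onto it. It also covers the rank-varying structures of \cite[\S 3.1]{abb}.

The {\it Hamiltonian} is the function
\[
  H(\lambda)=\frac12\sum_{i=1}^m\langle\lambda,X_i(x)\rangle^2
  =\frac12\max\{\langle\lambda,v\rangle^2\ :\ v\in\cD_x,\ |v|\le1\},\qquad \lambda\in T_x^*M.
\]
It is a quadratic form on each fiber, and it determines $\cD_x$ and its norm by duality. In particular, a diffeomorphism that preserves Hamiltonians is an isometry.

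Let $\Phi_t$ be the Hamiltonian flow of $H$. The exponential map $\exp=\pi\circ\Phi_1$ is smooth on its domain, an open subset of $T^*M$, and $\exp_x$ denotes its restriction to $T_x^*M$. Since $H$ is even,
\begin{equation}\label{eq:reverse}
  \pi(\Phi_{-1}(\xi))=\exp(-\xi)
\end{equation}
whenever either side is defined.

\subsection{Controls and multipliers}

Let $\cL=L^2([0,1],\bR^m)$, with norm $\|\cdot\|$. A point $x\in M$ and a {\it control} $u\in\cL$ determine a trajectory by
\[
  \dot\gamma(t)=\sum u_i(t)X_i(\gamma(t)),\qquad \gamma(0)=x.
\]
Let $\cU\subseteq M\times\cL$ be the set of pairs for which $\gamma$ exists on $[0,1]$, and put $E(x,u)=\gamma(1)$. The trajectory stays within distance $\|u\|$ of $x$, and
\[
  d(x,y)=\inf\{\|u\|\ :\ E(x,u)=y\}.
\]
A control attaining this infimum is a {\it minimizer} from $x$ to $y$.

A covector $\lambda\in T_x^*M$ in the domain of $\exp$ gives the control
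\[
  u^\lambda_i(t)=\langle\Phi_t(\lambda),X_i\rangle .
\]
The map $\lambda\mapsto u^\lambda\in\cL$ is smooth, and
\begin{equation}\label{eq:normal}
  E(x,u^\lambda)=\exp_x(\lambda),\qquad \tfrac12\|u^\lambda\|^2=H(\lambda).
\end{equation}

The following facts are standard; see \cite[Chapters 3, 4 and 8]{abb} or \cite[Chapters 1 and 2]{rif}.

\begin{proposition}\label{pr.std}
  For any sub-Riemannian structure:
  \begin{enumerate}[(1)]
  \item\label{it:c1} The set $\cU$ is open and $E:\cU\to M$ is of class $C^1$.
  \item\label{it:weak} Suppose that $(x_j,u_j)\in\cU$, that $x_j\to x$ and $u_j\to u$ weakly, and that the trajectories lie in a fixed compact set. Then $(x,u)\in\cU$ and $E(x_j,u_j)\to E(x,u)$.
  \item\label{it:mult} Let $(x,u)\in\cU$ and $y=E(x,u)$. Write $A=\partial_uE(x,u):\cL\to T_yM$, with adjoint $A^*:T_y^*M\to\cL$. A covector $\xi\in T_y^*M$ satisfies
    \begin{equation}\label{eq:mult}
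      A^*\xi=u
    \end{equation}
    if and only if $\lambda=\Phi_{-1}(\xi)$ is defined, lies over $x$, and $u=u^\lambda$.
  \end{enumerate}
\end{proposition}

A solution $\xi$ of \eqref{eq:mult} is called a {\it multiplier} for $(x,u)$. Part (\ref{it:mult}) comes from the formula $(A^*\xi)_i(t)=\langle\lambda(t),X_i\rangle$, where $\lambda(t)$ is the trajectory of the time-dependent Hamiltonian $\sum u_i(t)\langle-,X_i\rangle$ that ends at $\xi$. A minimizer may have no multiplier, or many. If $A$ is surjective it has exactly one, by the Lagrange multiplier rule.

\section{The squared distance revisited}\label{se.dist}

Throughout this section $M$ is a sub-Riemannian manifold of dimension $n$, and
\[
  D(x,y)=D_x(y)=\tfrac12d(x,y)^2 .
\]
Let $R(x)\in(0,\infty]$ be the supremum of the radii of the compact closed balls centered at $x$. The triangle inequality gives $R(y)\ge R(x)-d(x,y)$, so
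\[
  \Omega=\{(x,y)\ :\ d(x,y)<\min(R(x),R(y))\}
\]
is a symmetric open neighborhood of the diagonal. We write $\Omega_x=\{y:(x,y)\in\Omega\}$. When $M$ is complete, all closed balls are compact and $\Omega=M\times M$.

\subsection{Regular pairs}

The arguments in this subsection are those of \cite{agr,rt}; see also \cite[Chapter 11]{abb}, and \cite{br} for smoothness in both variables. We give them in full, both because $M$ may be incomplete and because the second variable is essential later.

\begin{lemma}\label{le.cpct}
  Every pair in $\Omega$ is joined by a minimizer. If $(x_j,y_j)\to(x,y)$ in $\Omega$ and $u_j$ is a minimizer from $x_j$ to $y_j$, then a subsequence of $(u_j)$ converges in norm to a minimizer from $x$ to $y$.
\end{lemma}
\begin{proof}
  Both claims follow by considering controls $u_j$ with $E(x_j,u_j)=y_j$ and $\|u_j\|\to d(x,y)$. For large $j$ their trajectories lie in a fixed compact ball around $x$. A subsequence converges weakly to some $u$, and $E(x,u)=y$ by Proposition \ref{pr.std}(\ref{it:weak}). Hence
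  \[
    d(x,y)\le\|u\|\le\lim\|u_j\|=d(x,y).
  \]
  So $u$ is a minimizer. Weak convergence together with convergence of the norms implies norm convergence.
\end{proof}

\begin{definition}
  A point $y\in\Omega_x$ is {\it supported for $x$} if there is a smooth function $\varphi$ near $y$ such that $D_x-\varphi$ has a local minimum at $y$.
\end{definition}

Supported points are dense in $\Omega_x$. Indeed, on a small closed coordinate ball with center $y_0$, the continuous function $D_x+C|\cdot-y_0|^2$ attains its minimum in the interior once $C$ is large.

\begin{lemma}\label{le.touch}
  Let $y$ be supported for $x$ by $\varphi$, and put $\xi=\dd\varphi_y$. There is exactly one minimizer from $x$ to $y$, and $\xi$ is a multiplier for it. Moreover,
  \begin{equation}\label{eq:touch}
    x=\exp_y(-\xi)\qquad\text{and}\qquad H(\xi)=D(x,y).
  \end{equation}
\end{lemma}
\begin{proof}
  Let $u$ be any minimizer from $x$ to $y$. For $v\in\cL$ near $u$,
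  \[
    \tfrac12\|v\|^2-\varphi(E(x,v))\ \ge\ (D_x-\varphi)(E(x,v))\ \ge\ (D_x-\varphi)(y),
  \]
  with equality throughout at $v=u$. The derivative of the left hand side therefore vanishes at $u$, which is \eqref{eq:mult}.

  By Proposition \ref{pr.std}(\ref{it:mult}), $u=u^\lambda$ for $\lambda=\Phi_{-1}(\xi)\in T_x^*M$. This determines $u$. The identities \eqref{eq:touch} follow from \eqref{eq:reverse}, \eqref{eq:normal} and the conservation of $H$ along its flow.
\end{proof}

\begin{definition}
  A pair $(x,y)\in\Omega$ is {\it regular} if there is exactly one minimizer from $x$ to $y$, and it equals $u^\lambda$ for some $\lambda\in T^*_xM$ at which the differential of $\exp_x$ is invertible.
\end{definition}

\begin{lemma}\label{le.joint}
  The function $D$ is smooth on a neighborhood in $M\times M$ of every regular pair. It is real-analytic there if the structure is.
\end{lemma}
\begin{proof}
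  Let $(x,y)$ be regular, with minimizer $u=u^\lambda$. The map $(\pi,\exp)$ has invertible differential at $\lambda$. It therefore has a local inverse $\Lambda$, defined near $(x,y)$ with $\Lambda(x,y)=\lambda$, which is smooth, or real-analytic in the analytic case. We claim that $D=H\circ\Lambda$ near $(x,y)$.

  By \eqref{eq:normal} and the chain rule, $A=\partial_uE(x,u)$ is surjective. The unique multiplier of $(x,u)$ is thus
  \[
    \Phi_1(\lambda)=(AA^*)^{-1}Au,
  \]
  where a chart around $y$ is used to identify tangent and cotangent spaces with $\bR^n$.

  Let $(x_j,y_j)\to(x,y)$, and choose minimizers $u_j$ from $x_j$ to $y_j$. By Lemma \ref{le.cpct} and the uniqueness of $u$, we have $u_j\to u$ in norm. The operators $A_j=\partial_uE(x_j,u_j)$ then converge to $A$, so they are surjective for large $j$. For such $j$ the minimizer $u_j$ has the multiplier
  \[
    \xi_j=(A_jA_j^*)^{-1}A_ju_j\ \longrightarrow\ \Phi_1(\lambda).
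  \]
  Hence $u_j=u^{\lambda_j}$, where $\lambda_j=\Phi_{-1}(\xi_j)\to\lambda$ and $(\pi,\exp)(\lambda_j)=(x_j,y_j)$. It follows that for large $j$
  \[
    \lambda_j=\Lambda(x_j,y_j)\qquad\text{and}\qquad D(x_j,y_j)=\tfrac12\|u_j\|^2=H(\Lambda(x_j,y_j)).
  \]
  The sequence $(x_j,y_j)$ was arbitrary, so the claim holds.
\end{proof}

\begin{lemma}[\cite{agr,rt}]\label{le.dense}
  For every $p\in M$, the points $q$ such that $(p,q)$ is regular are dense in $\Omega_p$.
\end{lemma}
\begin{proof}
  Let $O\subseteq\Omega_p$ be a non-empty open set contained in a chart, and identify the tangent and cotangent spaces over $O$ with $\bR^n$. Let $S$ be the dense subset of $O$ consisting of the points supported for $p$. For $q\in S$, let $u_q$ be the unique minimizer from $p$ to $q$, and set
  \[
    A_q=\partial_uE(p,u_q),\qquad Q_q=A_qA_q^*.
  \]
  By Lemma \ref{le.cpct} and uniqueness, $u_q$ depends continuously on $q\in S$. So do $A_q$ and the $n\times n$ matrix $Q_q$.

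  Choose $q_0\in S$ at which the rank of $Q_q$ is largest. Rank is lower semicontinuous, so after shrinking $O$ around $q_0$ we may assume that it is constant on $S$.

  Each $u_q$ has a multiplier by Lemma \ref{le.touch}, and $\ker Q_q=\ker A_q^*$. The multipliers of $(p,u_q)$ are therefore exactly the solutions of $Q_q\xi=A_qu_q$. One of them is
  \[
    \xi_q=Q_q^+A_qu_q,
  \]
  where $Q_q^+$ is the Moore--Penrose inverse. That inverse is continuous on matrices of a fixed rank. Thus $\lambda_q=\Phi_{-1}(\xi_q)\in T_p^*M$ depends continuously on $q\in S$, and it satisfies $u_q=u^{\lambda_q}$ and $\exp_p(\lambda_q)=q$.

  Let $C$ be a compact neighborhood of $\lambda_{q_0}$ in the domain of $\exp_p$. Shrinking $O$ again, we have $\lambda_q\in C$ for all $q\in S$. The image $Z$ of the set of critical points of $\exp_p$ lying in $C$ is compact, and it is null by Sard's theorem. So $O\setminus Z$ is open and non-empty, and it contains a point $q\in S$. The pair $(p,q)$ is regular.
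\end{proof}

\subsection{Exchanging the variables}

For $p\in M$ define
\[
  \Sigma_p=\{q\in\Omega_p\ :\ D\text{ is smooth on a neighborhood of }(p,q)\text{ in }M\times M\}.
\]
By Lemmas \ref{le.joint} and \ref{le.dense}, $\Sigma_p$ is open and dense in $\Omega_p$. When the structure is real-analytic, we may require real-analyticity in this definition, with the same conclusion.

The set $\Sigma_p$ was found by studying $D_p$ near $q$. Since $D$ is symmetric, its points also have the property that
\begin{center}
  {\it $D_q$ is smooth near $p$ for every $q\in\Sigma_p$,}
\end{center}
and nothing has been assumed about $p$. We next show that there are enough of these functions. This is the counterpart of \cite[Lemma 3.1]{cg}.

\begin{lemma}\label{le.span}
  Let $O\subseteq\Sigma_p$ be open and non-empty. Then the set
  \[
    \Xi=\{\dd(D_q)_p\ :\ q\in O\}\subseteq T_p^*M
  \]
  is not null; in particular it spans $T_p^*M$. Furthermore,
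  \begin{equation}\label{eq:eik}
    H(\dd(D_q)_p)=D(p,q),\qquad q\in\Sigma_p.
  \end{equation}
\end{lemma}
\begin{proof}
  For $q\in\Sigma_p$, the point $p\in\Omega_q$ is supported for $q$ by the function $\varphi=D_q$ itself. Lemma \ref{le.touch}, applied to $(x,y)=(q,p)$, gives \eqref{eq:eik} and
  \[
    q=\exp_p\big(-\dd(D_q)_p\big).
  \]
  Thus $O=\exp_p(-\Xi)$. If $\Xi$ were null, the non-empty open set $O$ would be null as well.
\end{proof}

\begin{theorem}\label{th.charts}
  Let $p$ be any point of $M$. For all $(q_1,\dots,q_n)$ in an open dense subset of $\Omega_p^n$, the map
  \[
    (D_{q_1},\dots,D_{q_n}):M\to\bR^n
  \]
  restricts to a smooth chart around $p$.
\end{theorem}
\begin{proof}
  By the inverse function theorem it suffices to consider the tuples in $\Sigma_p^n$ for which the covectors $\dd(D_{q_i})_p$ are linearly independent. They form an open set, because $\dd(D_q)_p$ is continuous in $q\in\Sigma_p$.

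  For density, let $O_1,\dots,O_n\subseteq\Sigma_p$ be open and non-empty. By Lemma \ref{le.span} we can choose $q_i\in O_i$ one after another, so that each $\dd(D_{q_i})_p$ lies outside the span of its predecessors.
\end{proof}

In particular, the smooth functions can be described in purely metric terms.

\begin{corollary}\label{cor.smooth}
  A function $f$ is smooth near $p$ if and only if the following holds. For every $(q_1,\dots,q_n)$ in some open dense subset of $\Omega_p^n$, there is a $g\in C^\infty(\bR^n)$ with $f=g(D_{q_1},\dots,D_{q_n})$ near $p$.
\end{corollary}
\begin{proof}
  The condition is necessary by Theorem \ref{th.charts}. It is sufficient because any open dense subset of $\Omega_p^n$ meets $\Sigma_p^n$.
\end{proof}

\section{Isometries: smoothness and rigidity}\label{se.main}

Let $M$ and $N$ be sub-Riemannian manifolds. We use the notation of Section \ref{se.dist} for both, adding subscripts where necessary. The results of this section all come from the following statement.

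\begin{proposition}\label{pr.core}
  Let $F:U\to U'$ be a homeomorphism between open subsets of $M$ and $N$, and let $p\in U$. Suppose there is a non-empty open set $W\subseteq U\cap\Omega_p$ with $F(W)\subseteq\Omega_{F(p)}$ and
  \begin{equation}\label{eq:partial}
    d_N(F(x),F(q))=d_M(x,q),\qquad x\in U,\ q\in W.
  \end{equation}
  Then $F$ is a diffeomorphism near $p$, real-analytic if both structures are, and
  \begin{equation}\label{eq:ham}
    H_M(\xi\circ\dd F_p)=H_N(\xi),\qquad \xi\in T^*_{F(p)}N.
  \end{equation}
\end{proposition}
\begin{proof}
  The set
  \[
    O=W\cap\Sigma_p\cap F^{-1}(\Sigma_{F(p)})
  \]
  is an intersection of two open dense subsets of $W$, so it is open and non-empty. For $q\in O$ the function $D_q$ is smooth near $p$, the function $D_{F(q)}$ is smooth near $F(p)$, and
  \begin{equation}\label{eq:pull}
    D_{F(q)}\circ F=D_q.
  \end{equation}

  Let $n=\dim N$. Lemma \ref{le.span}, applied to $F(O)\subseteq\Sigma_{F(p)}$, provides $q_1,\dots,q_n\in O$ such that
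  \[
    \psi=(D_{F(q_1)},\dots,D_{F(q_n)})
  \]
  is a chart around $F(p)$. By \eqref{eq:pull}, near $p$ we have
  \[
    F=\psi^{-1}\circ(D_{q_1},\dots,D_{q_n}),
  \]
  so $F$ is smooth there. The hypotheses are symmetric in $F$ and $F^{-1}$, so $F^{-1}$ is smooth near $F(p)$. In the real-analytic case, use the analytic versions of $\Sigma_p$ and $\Sigma_{F(p)}$.

  Finally, let $q\in O$ and $\xi=\dd(D_{F(q)})_{F(p)}$. Differentiating \eqref{eq:pull} gives $\xi\circ\dd F_p=\dd(D_q)_p$. By \eqref{eq:eik}, both sides of \eqref{eq:ham} equal $\frac12d_M(p,q)^2$ for this $\xi$. These covectors form a set that is not null, by Lemma \ref{le.span}. As both sides of \eqref{eq:ham} are quadratic forms in $\xi$, they coincide.
\end{proof}

\subsection{Smoothness}

\begin{theorem}\label{th.main}
  Let $M$ and $N$ be sub-Riemannian manifolds of the same dimension, let $U\subseteq M$ be open, and let $F:U\to N$ preserve distances in a neighborhood of each point. Then $F$ is a smooth local diffeomorphism, and $\dd F_p$ maps $\cD_p$ isometrically onto $\cD_{F(p)}$ for every $p\in U$. If both structures are real-analytic, so is $F$.

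  In particular, every isometry between sub-Riemannian manifolds is a smooth diffeomorphism.
\end{theorem}
\begin{proof}
  Fix $p\in U$ and shrink $U$ so that $F$ preserves all distances in it. Then $F$ is continuous and injective, so by invariance of domain it is a homeomorphism onto an open set. Proposition \ref{pr.core} applies with
  \[
    W=U\cap\Omega_p\cap F^{-1}(\Omega_{F(p)}),
  \]
  which is an open neighborhood of $p$. The claim about $\cD_p$ is the dual form of \eqref{eq:ham}.

  For the last statement, note that isometric manifolds are homeomorphic and hence have the same dimension.
\end{proof}

\begin{remark}
  The hypothesis on the dimensions cannot be dropped, in contrast with the Riemannian case. A length minimizer parametrized by arc length is a distance-preserving map from an interval, and by \cite{nonsmooth} it need not be smooth.
\end{remark}

\subsection{The isometry group}

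Let $\Iso(M)$ be the group of isometries of $M$, with the compact-open topology. We use three classical results.
\begin{itemize}
\item The isometry group of a connected locally compact metric space is locally compact and acts properly \cite{vdw,mast}.
\item A locally compact group acting continuously and faithfully by smooth diffeomorphisms on a connected manifold is a Lie group, and the action is smooth \cite[Chapter V]{mz}.
\item A smooth proper action of a Lie group preserves a smooth Riemannian metric \cite[\S 4.3]{pal}.
\end{itemize}
For the equiregular case of the next theorem, compare \cite{cld}.

\begin{theorem}\label{th.group}
  Let $M$ be a sub-Riemannian manifold of dimension $n$.
  \begin{enumerate}[(1)]
  \item $\Iso(M)$ is a Lie group. Its action on $M$ is smooth and proper, and preserves a smooth Riemannian metric.
  \item For any $p\in M$, an isometry $F$ is determined by $F(p)$ and $\dd F_p$.
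  \item If $\cD$ has constant rank $k$ near $p$, then $F$ is determined by $F(p)$ and the restriction of $\dd F_p$ to $\cD_p$, and
    \[
      \dim\Iso(M)\le n+\frac{k(k-1)}2.
    \]
  \end{enumerate}
\end{theorem}
\begin{proof}
  Part (1) follows from Theorem \ref{th.main} and the three results just quoted. Part (2) follows from (1), since it holds for isometries of a connected Riemannian manifold.

  For (3), suppose that $F(p)=p$ and that $\dd F_p$ is the identity on $\cD_p$. Choose a frame $Y_1,\dots,Y_k$ of $\cD$ near $p$. Then $F_*Y_i=\sum_j a_{ij}Y_j$ with smooth coefficients satisfying $a_{ij}(p)=\delta_{ij}$. For $I=(i_1,\dots,i_s)$ write $Y_I=[Y_{i_1},[\dots,Y_{i_s}]\dots]$. By the Leibniz rule,
  \[
    F_*Y_I-\sum_{J=(j_1,\dots,j_s)}a_{i_1j_1}\cdots a_{i_sj_s}Y_J
  \]
  is a combination, with smooth coefficients, of brackets of length less than $s$.

  Let $\cD^s_p$ be the span at $p$ of the brackets of length at most $s$. We have just shown that $\dd F_p$ preserves these spaces and induces the identity on each quotient $\cD_p^s/\cD_p^{s-1}$. They exhaust $T_pM$, so $\dd F_p$ is unipotent. By (1) it is also orthogonal, hence it is the identity, and $F=\mathrm{id}$ by (2).

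  The stabilizer of $p$ therefore embeds in the orthogonal group of $\cD_p$. The orbit of $p$ has dimension at most $n$, and the bound follows.
\end{proof}

\begin{remark}
  The points near which the rank is constant are dense, so the bound in (3) is always available. The first assertion of (3) can fail at other points. The reflection $(x,y)\mapsto(x,-y)$ of the Grushin plane fixes the origin and acts trivially on $\cD_0=\bR\,\partial_x$.
\end{remark}

\subsection{Partial distance data}

In Riemannian geometry, recovering a manifold from its distances to a subset is a standard step in inverse problems \cite{kkl,hlos}. Our use of \eqref{eq:eik} to recover the metric is modeled on that literature. The Riemannian arguments use the fact that geodesics do not branch, which fails in our setting \cite{mr}. The following lemma takes its place.

\begin{lemma}\label{le.sep}
  Let $M$ be complete and let $W\subseteq M$ be open and non-empty. If $d(x,-)=d(x',-)$ on $W$, then $x=x'$.
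\end{lemma}
\begin{proof}
  Choose $q\in W$ supported for $x$, by a function $\varphi$. Since $D_x=D_{x'}$ near $q$, the same function supports $q$ for $x'$. By \eqref{eq:touch}, both $x$ and $x'$ equal $\exp_q(-\dd\varphi_q)$.
\end{proof}

\begin{theorem}\label{th.data}
  Let $M$ and $N$ be complete sub-Riemannian manifolds, and let $\theta:W\to W'$ be a bijection between non-empty open subsets of $M$ and $N$. Suppose that
  \[
    \{d_M(x,-)|_W\ :\ x\in M\}=\{d_N(y,\theta(-))\ :\ y\in N\}
  \]
  as sets of functions on $W$. Then $\theta$ extends uniquely to an isometry $M\to N$, and this isometry is smooth.
\end{theorem}
\begin{proof}
  By Lemma \ref{le.sep}, applied in both manifolds, there is a unique map $F:M\to N$ with
  \[
    d_N(F(x),\theta(q))=d_M(x,q),\qquad x\in M,\ q\in W,
  \]
  and it is a bijection. Taking $x=q$ shows that $F$ extends $\theta$. Any isometric extension of $\theta$ satisfies the same identity, so it equals $F$.

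  If $x_j\to x$, then the sequence $F(x_j)$ is bounded, and hence relatively compact. Each of its limit points $y$ satisfies $d_N(y,\theta(-))=d_M(x,-)$ on $W$, so $y=F(x)$. Thus $F$ is continuous, and by symmetry so is $F^{-1}$.

  Completeness gives $\Omega_p=M$ and $\Omega_{F(p)}=N$ for every $p\in M$. Proposition \ref{pr.core} therefore applies at every point. It shows that $F$ is a diffeomorphism preserving the Hamiltonians, and hence an isometry.
\end{proof}

\section{Sub-Finsler manifolds}\label{se.finsler}

A {\it sub-Finsler structure} on $M$ consists of a smooth bracket-generating subbundle $\cD\subseteq TM$, of some rank $k$, and a continuous function $\|\cdot\|:\cD\to\bR$ that is a norm on each fiber. In this section $\|\cdot\|$ always denotes such a norm, and $d$ is the associated length distance.

We reduce to the sub-Riemannian case by the method that Matveev and Troyanov used for Finsler manifolds \cite{mt}. Let $B_x\subset\cD_x$ be the unit ball. The {\it Binet--Legendre inner product} on $\cD_x$ is dual to
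\[
  (\xi,\eta)\longmapsto\frac{k+2}{\vol(B_x)}\int_{B_x}\xi(v)\eta(v)\,\dd v,\qquad \xi,\eta\in\cD_x^*.
\]
It is preserved by every linear isometry of one normed space onto another.

\begin{definition}
  A sub-Finsler structure is {\it admissible} if its Binet--Legendre inner product depends smoothly on the base point. We then write $\rho$ for the resulting sub-Riemannian distance.
\end{definition}

There are two basic classes of examples.
\begin{itemize}
\item The norm is smooth away from the zero section. Admissibility is seen by writing the integrals in polar coordinates.
\item Near each point, $\cD$ has a smooth frame in which the norm is constant. The norm itself is then arbitrary; for instance it may be polyhedral.
\end{itemize}

The distances $d$ and $\rho$ are locally comparable. In particular $d$ induces the manifold topology, and a curve that is Lipschitz for $d$ is locally Lipschitz in charts.

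\begin{lemma}\label{le.speed}
  Let $c$ be a curve in $M$, differentiable at $t_0$, with
  \[
    \limsup_{t\to t_0}\frac{d(c(t),c(t_0))}{|t-t_0|}\le\ell<\infty.
  \]
  Then $\dot c(t_0)\in\cD$ and $\|\dot c(t_0)\|\le\ell$.
\end{lemma}
\begin{proof}
  Put $x=c(t_0)$. For $\xi\in T_x^*M$, let $\|\xi\|_*$ be the dual norm of its restriction to $\cD_x$, and choose a smooth $f$ with $\dd f_x=\xi$. Almost shortest horizontal curves from $x$ to nearby points stay near $x$. Integrating $\dd f$ along them gives
  \[
    |f(y)-f(x)|\le(\|\xi\|_*+o(1))\,d(x,y)\qquad\text{as }y\to x.
  \]
  Hence $|\langle\xi,\dot c(t_0)\rangle|\le\ell\|\xi\|_*$ for every $\xi$, and both assertions follow by duality.
\end{proof}

\begin{theorem}\label{th.finsler}
  Every isometry $F:M\to N$ between admissible sub-Finsler manifolds is a smooth diffeomorphism.
\end{theorem}
\begin{proof}
  By Theorem \ref{th.main}, it suffices to show that $F$ is also an isometry for the distances $\rho_M$ and $\rho_N$. Work in a connected open set $V\subseteq M$ on which $\cD$ has a Binet--Legendre orthonormal frame $X_1,\dots,X_k$, and such that $F(V)$ lies in a chart. We regard $F|_V$ as a map to $\bR^n$. For $a\in\bR^k\setminus\{0\}$ put $X_a=\sum a_iX_i$.

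  {\bf Step 1: speeds are preserved.} Let $\gamma$ be an integral curve of $X_a$, and let $c=F\circ\gamma$. Then $c$ is locally Lipschitz, so it is differentiable almost everywhere. By Lemma \ref{le.speed} it is horizontal, with $\|\dot c\|\le\|\dot\gamma\|$. On the other hand,
  \[
    d_M(\gamma(s),\gamma(t))=d_N(c(s),c(t))\le\int_s^t\|\dot c\|,\qquad s\le t.
  \]
  Applying Lemma \ref{le.speed} to $\gamma$ at the Lebesgue points of $\|\dot c\|$ gives the opposite inequality. So $\|\dot c\|=\|\dot\gamma\|$ almost everywhere.

  {\bf Step 2: the horizontal derivative is linear.} By Step 1 and Fubini's theorem in flow boxes, the derivative $X_aF$ of $F$ along the flow of $X_a$ exists almost everywhere in $V$, and
  \[
    X_aF(x)\in\cD_{F(x)},\qquad \|X_aF(x)\|=\|X_a(x)\|\qquad\text{for almost all }x.
  \]
  Since $F$ is locally uniformly Lipschitz along the flow lines, $X_aF$ is also the distributional derivative. Distributional derivatives are linear in the vector field, so for each $a$ we have $X_aF=\sum a_iX_iF$ almost everywhere.

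  Using all rational $a$ and then continuity in $a$, we find that for almost every $x$ the linear map
  \[
    L_x:\cD_x\to\cD_{F(x)},\qquad X_i(x)\mapsto X_iF(x),
  \]
  preserves norms. In particular, the rank of the distribution on $M$ is at most the rank on $N$. The same reasoning applies to $F^{-1}$, so the ranks agree. Thus $L_x$ is onto, and it preserves the Binet--Legendre inner products.

  {\bf Step 3: $F$ does not increase $\rho$.} By Step 2, for each $a$ the Binet--Legendre length of $X_aF$ equals $|a|$ almost everywhere. Hence
  \[
    \rho_N(F(\gamma(s)),F(\gamma(t)))\le|a|\,|t-s|
  \]
  for almost every integral curve $\gamma$ of $X_a$ in a flow box, and by continuity for all of them. It follows that
  \[
    \rho_N(F(\gamma(0)),F(\gamma(1)))\le\int_0^1|u(t)|\,\dd t
  \]
  for every trajectory $\gamma$ in $V$ whose control $u$ is piecewise constant. Such controls are dense in $L^2$, so by Proposition \ref{pr.std}(\ref{it:c1}) the inequality holds for all $L^2$ controls.

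  Any horizontal curve of finite length can be cut into finitely many pieces, each lying in some such $V$. Therefore $\rho_N(F(x),F(y))\le\rho_M(x,y)$ for all $x,y\in M$. Applying this to $F^{-1}$ as well completes the proof.
\end{proof}

\section{Harmonic coordinates}\label{se.harm}

The distance is not the only kernel whose variables can usefully be exchanged. Let $M$ be a sub-Riemannian manifold with a smooth positive density $\mu$, and let
\[
  \Delta=-\sum_{i=1}^mX_i^*X_i
\]
be its sub-Laplacian, with adjoints taken in $L^2(\mu)$. Its second-order part is $\sum X_i^2$. By H\"ormander's theorem \cite{hor}, a distribution $h$ is smooth wherever $\Delta h$ is. We call $h$ {\it harmonic} if $\Delta h=0$.

On equiregular manifolds, charts whose horizontal components are harmonic were constructed in \cite{cclo}. Charts with all components harmonic were obtained recently in \cite{npw}, under a homogeneity hypothesis that covers Lie groups. No hypothesis is needed. The duality argument below is of the kind used by Lax and Malgrange for Runge approximation \cite{lax,mal}.

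\begin{theorem}\label{th.harm}
  Around every point $p\in M$ there is a chart whose components are all harmonic.
\end{theorem}
\begin{proof}
  Some $X_i$ is non-zero at $p$, since otherwise all brackets would vanish there. Let $V\ni p$ be a relatively compact coordinate box in which this field is a coordinate vector field. By the one-dimensional Poincar\'e inequality, $-\Delta$ is bounded below by a positive constant on $C_c^\infty(V)\subset L^2(V,\mu)$. Its Friedrichs extension therefore has a bounded inverse $G$, the Green operator, and
  \[
    -\Delta Gf=f,\qquad G(-\Delta f)=f,\qquad f\in C_c^\infty(V).
  \]
  By H\"ormander's theorem and the closed graph theorem, $G$ maps $C_c^\infty(V)$ continuously into $C^\infty(V)$.

  We must show that the differentials at $p$ of the functions harmonic near $p$ span $T_p^*M$. Suppose instead that they all vanish on some non-zero $v\in T_pM$. Define a distribution on $V$ by
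  \[
    w(f)=\dd(Gf)_p(v).
  \]
  This is the derivative of the Green kernel in its first variable, regarded as a distribution in the second.

  If $f$ vanishes near $p$, then $Gf$ is harmonic near $p$, and so $w(f)=0$. Hence $w$ is supported at $p$. Moreover,
  \begin{equation}\label{eq:green}
    w(-\Delta f)=\dd f_p(v),\qquad f\in C_c^\infty(V),
  \end{equation}
  so $w\neq0$. We can thus write $w(f)=\sum_{|\alpha|\le s}c_\alpha\partial^\alpha f(p)$, with $c_\alpha\neq0$ for some $\alpha$ of length $s$.

  The terms of order $s+2$ on the left of \eqref{eq:green} have symbol
  \[
    -\Big(\sum_{|\alpha|=s}c_\alpha\xi^\alpha\Big)\sum_{i=1}^m\langle\xi,X_i(p)\rangle^2 .
  \]
  This is a product of two non-zero polynomials, so the left side of \eqref{eq:green} has order $s+2\ge2$. The right side has order one, a contradiction.
\end{proof}

This gives the smoothness of harmonic morphisms, proved in \cite{npw} under their homogeneity hypothesis, for all sub-Riemannian manifolds.

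\begin{corollary}
  Let $F:M\to N$ be a continuous map between sub-Riemannian manifolds with smooth positive densities. Suppose that $h\circ F$ is harmonic on $F^{-1}(V)$ whenever $h$ is harmonic on an open set $V\subseteq N$. Then $F$ is smooth.
\end{corollary}
\begin{proof}
  In a chart of $N$ provided by Theorem \ref{th.harm}, the components of $F$ are harmonic, and hence smooth.
\end{proof}

\end{document}
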